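# Product-Anchored Squares: Learning Discrete Distributions with Small Dual Total Correlation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Discrete diffusion models generate a sequence in few parallel steps when the data distribution has small total correlation or small dual total correlation. These guarantees take the conditional marginals of the distribution as given, and it has remained open whether either condition allows the distribution to be learned from samples. We settle this question. We propose Product-Anchored Squares (PAS), which finds a list of product distributions and then fits squares of low-degree functions around them by convex optimization. PAS learns every distribution on $[q]^n$ with dual total correlation at most $D$, to Hellinger distance $\varepsilon$, with $(nq)^{O(D/\varepsilon^2+\log(1/\varepsilon))}$ samples and time. It needs no other assumption, tolerates misspecification, and supports few-step sampling. We also show that $(nq)^{\Omega(D/\varepsilon^2)}$ samples are necessary when $1\ll D/\varepsilon^2\le\sqrt n$ and $\varepsilon$ is below an absolute constant. Over a wide range of sample sizes $m$, the minimax risk in total variation is therefore of order $\sqrt{D\log(nq)/\log m}$. In contrast, learning under bounded total correlation requires exponentially many samples.

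*Keywords:* distribution learning, dual total correlation, latent variables, masked diffusion models, minimax rates.

## 1 Introduction

Many data sets consist of long vectors of discrete symbols, such as sentences, genotypes and lists of diagnoses. A general distribution on $[q]^n$ has $q^n-1$ parameters. Any feasible generative method must therefore use some limit on the dependence among the coordinates.

Two classical quantities express such a limit without a parametric model. For $X\sim P$, the *total correlation* and the *dual total correlation* (Han 1978) are
$$
\mathrm{TC}(P)=\sum_{i=1}^nH(X_i)-H(X),\qquad \mathrm{DTC}(P)=H(X)-\sum_{i=1}^nH(X_i\mid X_{-i}).
$$
Both are nonnegative and vanish exactly on product distributions. They now serve as measures of intrinsic complexity in the theory of discrete diffusion. Given the conditional marginals of $P$, a masked diffusion model samples to constant accuracy in $O\{(1+\min(\mathrm{TC},\mathrm{DTC}))\log n\}$ parallel steps (Chen, Cong and Li 2025).

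In this work we ask what these conditions achieve when only samples from $P$ are available. A satisfactory method should use a number of samples and an amount of time polynomial in the dimension. It should allow arbitrarily rare symbols, and it should return a model from which one can sample quickly. The next subsection describes a method with these properties for the class
$$
\mathcal P_D=\{P\text{ on }[q]^n:\ \mathrm{DTC}(P)\le D\}.
$$

### 1.1 Product-Anchored Squares (PAS)

A distribution in $\mathcal P_D$ need not come with a latent variable, but we show that one can always be constructed. This variable carries $O(D)$ nats about $X$, and each of its values determines a product distribution, which we call an *anchor*. Given the latent variable, the square root of the conditional law of $X$ is close to a function of low degree around the anchor.

PAS estimates this representation in two stages. It first locates the anchors coarsely, starting from the uniform distribution and repeatedly halving the distance to the target. It then maximizes the likelihood over all mixtures of squares of low-degree functions around the estimated anchors. The second stage is a convex program, and it absorbs the error of the first through a modest increase in degree.

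### 1.2 Related work

Austin (2020) proved that a distribution with small DTC is a low-information mixture of distributions that are close to products in a transportation metric. Such closeness does not control total variation, and the result is not algorithmic. Sampling guarantees in terms of TC and DTC were established by Chen, Cong and Li (2025), Zhao and Cai (2026), Dmitriev, Huang and Wei (2026), and Chen and Wang (2026). As Wu and Cai (2026) point out, these analyses leave the cost of learning the predictor unquantified.

Existing statistical guarantees concern other classes. The minimax rates of Cho and Wu (2026) scale with the size of the whole state space. Wu and Cai (2026) analyze empirical risk minimization for distributions near a mixture of hidden Markov trees, and Sheriff (2026) assumes a mixing condition along the sequence. Feldman, O'Donnell and Servedio (2008) and Chen and Moitra (2019) learn mixtures of $k$ product distributions with a running-time exponent polynomial in $k$. Such mixtures have $\mathrm{DTC}\le\log k$, but $\mathcal P_D$ is much larger (Remark 3.2). We know of no earlier polynomial bound for $\mathcal P_D$ at fixed $D$ and accuracy, even on the sample size alone.

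Our proofs use several known ideas. Low-degree learning goes back to Linial, Mansour and Nisan (1993), and Gatmiry, Kelner and Lee (2024) use polynomial approximation around estimated centers for Gaussian mixtures. Positive semidefinite density models are studied by Rudi and Ciliberto (2021), and the robustness of maximum likelihood on convex models by Baraud and Birgé (2018).

Our first stage is a form of list-decodable estimation (Charikar, Steinhardt and Valiant 2017) based on high moments (Diakonikolas, Kane and Stewart 2018; Kothari, Steinhardt and Steurer 2018). Selecting pairs of samples whose differences have bounded moments is due to Diakonikolas et al. (2022). Test vectors bounded in both a maximum norm and a weighted Euclidean norm were used for binary products by Arulandu et al. (2025).

### 1.3 Contribution

On the methodological side, we give an algorithm that learns all of $\mathcal P_D$ in time polynomial in $n$ and $q$, for every fixed $D$ and accuracy. Its output has exactly computable conditional marginals. This yields an end-to-end guarantee for few-step masked sampling under a DTC bound alone.

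On the theoretical side, we determine the exponent of both the sample size and the running time up to a constant factor. It is $\Theta(D/\varepsilon^2)$ whenever $C\log(1/\varepsilon)\le D/\varepsilon^2\le\sqrt n$ and $\varepsilon\le1/32$. We also separate the two correlation measures: either one makes sampling fast, but only DTC makes learning possible.

### 1.4 Organization of the paper and notations

Section 2 presents PAS, Section 3 states the guarantees, and Section 4 discusses what remains open. All proofs are in the supplementary material that follows.

Throughout, $q\ge2$, logarithms are natural unless indicated, and $C$ and all implied constants are absolute. The Hellinger distance is $h(P,Q)=\|\sqrt P-\sqrt Q\|_2$. We use the standard facts that $\mathrm d_{\rm TV}\le h\le\sqrt2$, that $h^2\le\mathrm{KL}$, and that $h^2$ is jointly convex.

A product distribution $Q$ is identified with its vector of marginals $(Q_{is})\in\mathbb R^{nq}$, and $\mathbf 1_x\in\{0,1\}^{nq}$ is the one-hot encoding of $x$. For products $Q,Q'$ and an arbitrary $P$, define
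$$
\Delta(Q,Q')=\sum_ih^2(Q_i,Q'_i),\qquad 
\mathcal E(P,Q)=\sum_i\mathbb E_{X\sim P}\,\mathrm{KL}\big(P_i(\cdot\mid X_{-i})\,\|\,Q_i\big).
$$
We need two elementary relations (see Austin 2020). If $P^y$ is the law of $X$ given $Y=y$, then
$$
\mathcal E(P,Q)=\mathrm{DTC}(P)+\mathrm{KL}(P\|Q),\qquad 
\mathrm{DTC}(P)\le I(X;Y)+\mathbb E\,\mathrm{DTC}(P^Y).\tag{1.1}
$$
The first follows by expanding the definitions. The second follows from $H(X_i\mid X_{-i})\ge H(X_i\mid X_{-i},Y)$. Running times count arithmetic operations on real numbers.

## 2 Methodology

We begin with two examples of the distributions that PAS covers. By (1.1), any mixture of $k$ such examples is also covered, at the cost of adding $\log k$ to $D$.

**Example 2.1 (Latent variable models).** Suppose the coordinates are independent given a latent variable $W$. Then $\mathrm{DTC}(P)\le I(X;W)$, whatever the latent space and the link functions may be.

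**Example 2.2 (Weak interactions of any order).** Let $P\propto e^f$ on $\{\pm1\}^n$, with $f$ multilinear. Comparing with the uniform distribution in (1.1) gives $\mathrm{DTC}(P)\le\mathbb E_P\|\nabla f\|_2^2$.

Given $D\ge0$ and $\varepsilon,\delta\in(0,1/2]$, PAS uses the parameters
$$
\begin{gathered}
K=1+D/\varepsilon^2,\qquad \alpha=e^{-4(K+1)}/16,\qquad t=\lceil4+3\log(1/\alpha)\rceil,\qquad R_0=40000\,t,\\
d=2\lceil K\rceil+3R_0+\lceil2\log_2(1/\varepsilon)\rceil,\qquad 
L=\Big\lceil(20/\alpha^2)^{\log_2(2n)}\log\frac2{\delta\varepsilon^2}\Big\rceil .
\end{gathered}\tag{2.1}
$$
In particular, $t\le d=O\{D/\varepsilon^2+\log(1/\varepsilon)\}$. The procedure Refine and the model $\mathcal C$ are defined in the next two subsections.

> **Algorithm 1: Product-Anchored Squares**
>
> **Input:** independent samples from $P$; parameters $D,\varepsilon,\delta$.
>
> **Training.**
> *(i) Anchor search.* Set $Q$ to be uniform and $R=2n$. While $R\ge R_0$, replace $Q$ by $\mathrm{Refine}(Q,R)$ and then halve $R$. Perform $L$ independent runs, with results $Q^{(1)},\dots,Q^{(L)}$.
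>
> *(ii) Likelihood fit.* Draw $\lceil C\varepsilon^{-4}\{L(nq)^{2d}+\log(2/\delta)\}\rceil$ fresh samples. Find $\hat P\in\mathcal C$ whose average log-likelihood is within $\varepsilon^2$ of the maximum.
>
> **Sampling.** Generate the coordinates from the conditional marginals of $\hat P$, one at a time or in parallel batches.
>
> **Output:** $\hat P$.

### 2.1 Locating the anchors

For a product distribution $Q$ and a radius $R$, consider the test vectors
$$
\mathcal V=\Big\{v\in\mathbb R^{nq}:\ 1-v_{is}^2\ge0\text{ for all }i,s,\quad R-\sum_{i,s}Q_{is}v_{is}^2\ge0\Big\}.
$$
We optimize over $\mathcal V$ through a sum-of-squares relaxation. Let $\mathcal S_k$ be the cone of finite sums of polynomials $g^2c_1\cdots c_r$ in $v$. Here each $c_j$ is one of the quadratic constraints defining $\mathcal V$, repetitions are allowed, and $\deg g+r\le k$.

A *pseudo-expectation* is a linear functional $\Lambda$ on polynomials of degree at most $2t$ such that $\Lambda(1)=1$ and $\Lambda\ge0$ on $\mathcal S_t$. Evaluation at any $v\in\mathcal V$ is one example.

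$\mathrm{Refine}(Q,R)$ has three steps. Put $M=10^4(nq)^{4t}$ and $B=(20tR)^t$, and let $\hat{\mathbb E}$ denote averaging over indices in $[M]$.

1. Draw fresh samples $x_1,\dots,x_M,y_1,\dots,y_M$.
2. Find weights $\kappa\in[0,1]^{M\times M}$ that maximize, to within $\alpha^2/16$, the concave function
$$
J(\kappa)=\hat{\mathbb E}_{j,k}\kappa_{jk}-\frac{\alpha^2}{32B}\,c(\kappa),\qquad 
c(\kappa)=\max_\Lambda\hat{\mathbb E}_{j,k}\,\kappa_{jk}\,\Lambda\big(\langle v,\mathbf 1_{x_j}-\mathbf 1_{y_k}\rangle^{2t}\big).\tag{2.2}
$$
3. Choose $j$ uniformly and return the product distribution with marginals $\mu_j=\sum_k\kappa_{jk}\mathbf 1_{y_k}/\sum_k\kappa_{jk}$. If row $j$ vanishes, return $Q$.

The program keeps as many pairs as it can while their differences resemble those of two draws from a single product distribution.

### 2.2 Square models around the anchors

Regard a function on $[q]^n$ as an element of $(\mathbb R^q)^{\otimes n}$. For a product distribution $Q$, let $\pi_i=I-\sqrt{Q_i}\sqrt{Q_i}^{\top}$ act on the $i$th factor, and put $G_Q=\sum_i\pi_i$. Let $V_d(Q)$ be the span of the eigenvectors of $G_Q$ with eigenvalue at most $d$.

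To obtain a basis, extend $u_{i0}=\sqrt{Q_i}$ to an orthonormal basis $u_{i0},\dots,u_{i,q-1}$ of $\mathbb R^q$. The tensors $\bigotimes_iu_{i,I_i}$ with at most $d$ nonzero indices $I_i$ form an orthonormal basis of $V_d(Q)$. There are at most $(nq)^d$ of them.

Let $\phi_a(x)$ list the values at $x$ of this basis for $Q^{(a)}$. The model $\mathcal C$ consists of the distributions
$$
p(x)=(1-\varepsilon^2)\sum_{a=1}^L\phi_a(x)^\top\rho_a\,\phi_a(x)+\varepsilon^2q^{-n},\qquad \rho_a\succeq0,\quad\sum_a\operatorname{tr}\rho_a=1.\tag{2.3}
$$

**Remark 2.1.** Summing out $x_i$ in (2.3) replaces $u_{ib}(x_i)u_{ib'}(x_i)$ by $1$ if $b=b'$ and by $0$ otherwise. Hence every marginal and conditional probability of $\hat P$ can be computed exactly in time $L(nq)^{O(d)}$.

## 3 Theoretical analysis

We let $P$ be an arbitrary distribution on $[q]^n$ and measure its misspecification by $\eta=\min_{P^*\in\mathcal P_D}h(P,P^*)$. Our first result constructs the latent variable.

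**Lemma 3.1.** *Let $X\sim P^*\in\mathcal P_D$. There are a finite-valued random variable $Y$ and product distributions $Q^y$ such that the conditional laws $P^y$ of $X$ given $Y=y$ satisfy*
$$
\mathbb E\,\mathcal E(P^Y,Q^Y)\le4D,\qquad I(X;Y)\le5D .
$$

Together with (1.1), this shows that the infimum of $I(X;Y)+\mathbb E\,\mathcal E(P^Y,Q^Y)$ equals the DTC up to a factor of 9. Neither $Y$ nor the anchors $Q^y$ are observed. The main theorem accounts for estimating them.

**Theorem 3.1.** *With probability at least $1-\delta$, the output of Algorithm 1 satisfies*
$$
h(P,\hat P)\le30\eta+51\varepsilon .
$$
*The sample size and running time are at most $(nq)^{O(D/\varepsilon^2+\log(1/\varepsilon))}\log^{O(1)}(2/\delta)$.*

The error comes from truncating the degree, missing some anchors, and fitting the model. We treat these three sources in turn and then give the lower bound.

### 3.1 On the approximation error

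An anchor that is wrong by $R$ costs only $O(R)$ additional degrees.

**Lemma 3.2.** *Let $P'$ be any distribution, let $Q,Q'$ be products with $\Delta(Q,Q')\le R$, and let $d_0,d\ge1$ be integers. There is a unit vector $g\in V_d(Q')$ with*
$$
h^2(P',g^2)\le4\,\mathcal E(P',Q)/d_0+4e^{2R}3^{d_0}2^{-d}.
$$

### 3.2 Anchor recovery

Call a product distribution $\theta$ *$\alpha$-heavy* if $\sum_x\min\{P(x),\theta(x)\}\ge\alpha$. The next theorem holds for every $P$ and every $\alpha\in(0,1]$, with $t$ and $R_0$ as in (2.1).

**Theorem 3.2.** *Let $\theta$ be $\alpha$-heavy. If $R\ge R_0$ and $\Delta(Q,\theta)\le R$, then with probability at least $\alpha^2/20$, $\mathrm{Refine}(Q,R)$ returns a product $\mu$ with $\Delta(\mu,\theta)\le R/2$. Consequently, one run of the anchor search ends with $\Delta(Q,\theta)\le R_0$ with probability at least $(\alpha^2/20)^{\log_2(2n)}$.*

Each halving succeeds with a probability that does not depend on the dimension. As there are only logarithmically many halvings, polynomially many runs suffice.

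### 3.3 On the estimation error and few-step generation

**Proposition 3.1.** *Let $\mathcal C$ be a convex class of positive distributions whose span has dimension at most $s$, and fix $p\in\mathcal C$. Suppose $\hat p\in\mathcal C$ maximizes to within $\varepsilon^2$ the average log-likelihood of at least $C\varepsilon^{-4}\{s+\log(2/\delta)\}$ samples from $P$. Then $h(P,\hat p)\le6h(P,p)+3\varepsilon$ with probability at least $1-\delta/2$.*

Closeness of $\hat P$ to $P$ does not by itself justify parallel unmasking with the marginals of $\hat P$. However, every member of the model (2.3) has small DTC.

**Proposition 3.2.** *For fixed $\delta$, we have $\mathrm{DTC}(\hat P)=O\{d\log(nq)\}$. On the event of Theorem 3.1, a masked sampler using the conditional marginals of $\hat P$ and $O\{\varepsilon^{-2}d\log^2(nq)\}$ parallel steps has output law within Hellinger distance $30\eta+52\varepsilon$ of $P$.*

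### 3.4 Optimality

**Theorem 3.3.** *Let $0<\varepsilon\le1/32$, let $b\le n$ be an odd positive integer, and put $N=\binom nb\lfloor q/2\rfloor^b$. Suppose an estimator based on $m$ samples achieves $\mathrm d_{\rm TV}(P,\hat P)\le\varepsilon$ with probability at least $1/2$ for every $P$ satisfying*
$$
\mathrm{DTC}(P)\le1024\,b\varepsilon^2\quad\text{and}\quad\mathrm{TC}(P)\le256\,\varepsilon^2 .
$$
*Then $m\ge(N-512)/(2^{16}\varepsilon^2)$.*

For $b\le\sqrt n$ and $n\ge81$, we have
$$
N\ge\{nq/(3b)\}^b\ge(nq)^{b/4}.\tag{3.1}
$$
Taking $b\asymp D/\varepsilon^2$ matches the exponent in Theorem 3.1. In terms of risk, the two theorems give the following.

**Corollary 3.1.** *If $1\le D\le\log m/\log(nq)\le\sqrt n/10$, then*
$$
\inf_{\hat P}\sup_{P\in\mathcal P_D}\mathbb E\,\mathrm d_{\rm TV}(P,\hat P)\asymp\sqrt{\frac{D\log(nq)}{\log m}},
$$
*and this rate is attained in time polynomial in $m$.*

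**Remark 3.1.** Taking $b$ near $n/2$ in Theorem 3.3 shows that the class $\{\mathrm{TC}\le256\varepsilon^2\}$ requires $2^{\Omega(n)}$ samples. Few-step sampling guarantees based on TC alone therefore have no efficient learning counterpart.

**Remark 3.2.** Mixtures of $k$ products have an $\varepsilon/2$-net in total variation with log-cardinality $O\{knq\log(knq/\varepsilon)\}$. For large $N$, apply a union bound over this net in (E.1) below. Some distribution in Theorem 3.3 is then $\varepsilon/2$-far from every such mixture, unless $knq\log(knq/\varepsilon)\gtrsim N$. Thus, in the range of Section 1.3, approximating $\mathcal P_D$ takes $(nq)^{\Omega(D/\varepsilon^2)}$ product components.

## 4 Discussion

A bound on the dual total correlation is enough to learn a discrete distribution in polynomial time. The argument constructs a latent variable of low information, locates its anchors coarsely, and recovers the remaining dependence by a convex fit. For $D\ge1$, the statistical and computational exponents agree up to a constant factor throughout the range considered.

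Three questions remain. We do not know whether the term $\log(1/\varepsilon)$ in the exponent is needed in the nearly independent regime $D\ll\varepsilon^2\log(1/\varepsilon)$. The constants in (2.1) are far too large for practical use, and we have not tried to optimize them. Finally, our guarantees concern PAS, and it would be valuable to know whether gradient training of a neural mask predictor attains the same rate.

## Supplementary material

### A. Proofs of Lemmas 3.1 and 3.2

**Proof of Lemma 3.1.** For $A\subseteq[n]$, let
$$
w_i(A)=H(X_i\mid X_{A\setminus\{i\}})-H(X_i\mid X_{-i}).
$$
This quantity is nonnegative and nonincreasing in $A$. Let $A_p$ contain each index independently with probability $p$, and put $w(p)=\sum_i\mathbb E\,w_i(A_p)$.

Order the coordinates by independent uniform times and apply the chain rule for entropy. This gives $\int_0^1w(p)\,dp=\mathrm{DTC}(P^*)$, a continuous form of the information-curve identity of Chen, Cong and Li (2025). By monotonicity, $w(1/2)\le2D$. Since $A_{1/2}$ and its complement have the same law, there is a partition $[n]=S\cup T$ with
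$$
\sum_i\{w_i(S)+w_i(T)\}\le4D.\tag{A.1}
$$

Given $X$, draw $Y_S$ from the conditional law of $X_S$ given $X_T$. Independently, draw $Y_T$ from the conditional law of $X_T$ given $X_S$. Put $Y=(Y_S,Y_T)$. Both $(X_S,Y_T)$ and $(Y_S,X_T)$ have law $P^*$. Let $Q_i^y$ be the law of $X_i$ given $X_T=y_T$ if $i\in S$, and given $X_S=y_S$ if $i\in T$.

Fix $i\in S$. Then $-\mathbb E\log Q_i^Y(X_i)=H(X_i\mid X_T)$. Since $Y_S$ is independent of $(X_S,Y_T)$ given $X_T$,
$$
I(X_i;Y\mid X_{-i})=H(Y_T\mid X_{-i})-H(Y_T\mid X_S)\le I(X_i;Y_T\mid X_{S\setminus\{i\}})=w_i(S).
$$
The $i$th term of $\mathbb E\,\mathcal E(P^Y,Q^Y)$ is therefore
$$
H(X_i\mid X_T)-H(X_i\mid X_{-i},Y)=w_i(T)+I(X_i;Y\mid X_{-i})\le w_i(T)+w_i(S).
$$
The case $i\in T$ is symmetric, so (A.1) gives the first bound. For the second, use $H(X\mid Y)\ge\sum_iH(X_i\mid X_{-i},Y)$ to get
$$
I(X;Y)\le\mathrm{DTC}(P^*)+\sum_iI(X_i;Y\mid X_{-i})\le5D.\qquad\square
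$$

**Proof of Lemma 3.2.** For a unit vector $f$,
$$
\langle f,\pi_if\rangle=1-\sum_{x_{-i}}\Big(\sum_sf(s,x_{-i})\sqrt{Q_{is}}\Big)^2.\tag{A.2}
$$
For $f=\sqrt{P'}$ this equals $\mathbb E(1-\beta_i^2)$, where $\beta_i=\sum_s\sqrt{P'_i(s\mid X_{-i})Q_{is}}$. By Jensen's inequality,
$$
1-\beta_i^2\le-2\log\beta_i\le\mathrm{KL}\big(P'_i(\cdot\mid X_{-i})\|Q_i\big).
$$
Hence $\langle\sqrt{P'},G_Q\sqrt{P'}\rangle\le\mathcal E(P',Q)$. The projection $f_0$ of $\sqrt{P'}$ onto $V_{d_0}(Q)$ thus satisfies $\|\sqrt{P'}-f_0\|^2\le\mathcal E(P',Q)/d_0$.

Let $\pi_i'$ be the projections associated with $Q'$, and put $h_i=h(Q_i,Q'_i)$. Then $\|\pi_i-\pi_i'\|_{\rm op}\le h_i$, so $\pi_i'\preceq2\pi_i+2h_i^2I$. It follows that
$$
I+\pi'_i\preceq(1+2h_i^2)(I+2\pi_i).
$$
Tensor products preserve inequalities between positive semidefinite matrices, so $2^{G_{Q'}}\preceq e^{2R}3^{G_Q}$. The squared distance from $f_0$ to $V_d(Q')$ is therefore at most $e^{2R}3^{d_0}2^{-d}$.

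The distance $z$ from $\sqrt{P'}$ to $V_d(Q')$ now satisfies $z^2\le2\mathcal E(P',Q)/d_0+2e^{2R}3^{d_0}2^{-d}$. For a nearest unit vector $g\in V_d(Q')$,
$$
h^2(P',g^2)\le\|\sqrt{P'}-g\|^2=2-2\sqrt{1-z^2}\le2z^2.\qquad\square
$$

### B. Proof of Theorem 3.2

Throughout this section, $\Delta(Q,\theta)\le R$ and $R\ge R_0\ge t$. Write $\|z\|_{\mathcal V}=\sup_{v\in\mathcal V}\langle v,z\rangle$.

**Lemma B.1.** *If $\mu$ is a product distribution and $\|\mu-\theta\|_{\mathcal V}\le R/4$, then $\Delta(\mu,\theta)\le R/2$.*

*Proof.* Define $v=(\mu-\theta)/(\mu+\theta)$ entrywise, with $0/0=0$, and put $T=\langle v,\mu-\theta\rangle$. Then $|v_{is}|\le1$, $\Delta(\mu,\theta)\le T$, and $\sum\theta_{is}v_{is}^2\le T$. We may assume $T>0$.

Since $Q_{is}\le2\theta_{is}+2(\sqrt{Q_{is}}-\sqrt{\theta_{is}})^2$, we have $\sum Q_{is}v_{is}^2\le2T+2R$. Thus $\frac12\min(1,\sqrt{R/T})\,v\in\mathcal V$. The hypothesis gives $\min(T,\sqrt{RT})\le R/2$, which forces $T\le R/2$. $\square$

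**Lemma B.2.** *Let $\Lambda$ be a pseudo-expectation. Its value on every monomial of degree $2t$ lies in $[-1,1]$. Moreover, for independent $X,X'\sim\theta$,*
$$
\mathbb E\,\Lambda\big(\langle v,\mathbf 1_X-\mathbf 1_{X'}\rangle^{2t}\big)\le B.
$$

*Proof.* In this proof, $f\preceq g$ means $g-f\in\mathcal S_1$ for quadratic polynomials, and $g-f\in\mathcal S_t$ for polynomials of degree $2t$. Since $\mathcal S_k\mathcal S_l\subseteq\mathcal S_{k+l}$, a telescoping sum shows that $t$ quadratic inequalities $0\preceq f_j\preceq g_j$ may be multiplied.

If $f,g$ are monomials of degree $t$, then $\pm fg\preceq(f^2+g^2)/2\preceq1$. This proves the first claim.

Let $a_i=v_{i,X_i}-v_{i,X_i'}$. These random linear forms are independent and symmetric. Only even exponents survive in the expansion of $\mathbb E(\sum_ia_i)^{2t}$. The multinomial coefficient of $\prod_i a_i^{2k_i}$ there is at most $(2t)!/(2^tt!)\le t^t$ times its coefficient in $(\sum_ia_i^2)^t$. Hence
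$$
\mathbb E\Big(\sum_ia_i\Big)^{2t}\preceq t^t\,\mathbb E\Big(\sum_ia_i^2\Big)^t.
$$
We have $a_i^2\preceq2v_{i,X_i}^2+2v_{i,X_i'}^2\preceq4$. Also,
$$
F:=\sum_i\mathbb Ea_i^2\preceq4\sum\theta_{is}v_{is}^2\preceq8\sum Q_{is}v_{is}^2+8\sum(\sqrt{\theta_{is}}-\sqrt{Q_{is}})^2v_{is}^2\preceq16R .
$$

Expand $(\sum_ia_i^2)^t$ over sequences of $t$ indices, and group the sequences by the set of positions at which an index first appears. At each other position there are at most $t$ choices of index, and we bound the factor by 4. The first appearances have distinct indices, so their expectation factors. Dropping the requirement of distinctness then gives
$$
\mathbb E\Big(\sum_ia_i^2\Big)^t\preceq\sum_k\binom tkF^k(4t)^{t-k}\preceq(16R+4t)^t\preceq(20R)^t .
$$
Applying $\Lambda$ finishes the proof. $\square$

**Proof of Theorem 3.2.**

*Step 1: a good event for the samples.* Let $\omega(x)=\min\{1,\theta(x)/P(x)\}$ on the support of $P$. Then $\omega P\le\theta$ and $\mathbb E_P\omega\ge\alpha$. Put $\kappa^\circ_{jk}=\omega(x_j)\omega(y_k)$ and $f_v(x)=\langle v,\mathbf 1_x-\theta\rangle$. We claim that, with probability at least $0.97$,
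$$
\hat{\mathbb E}\kappa^\circ\ge\alpha^2/4,\qquad c(\kappa^\circ)\le2B,\qquad\sup_{v\in\mathcal V}\hat{\mathbb E}_j\,\omega(x_j)f_v(x_j)^{2t}\le2B.\tag{B.1}
$$

By Chebyshev's inequality, each of $\hat{\mathbb E}_j\omega(x_j)$ and $\hat{\mathbb E}_k\omega(y_k)$ is below $\alpha/2$ with probability at most $4/(M\alpha)<0.001$. This handles the first bound.

For the other two, consider the tensors
$$
\hat{\mathbb E}_{j,k}\,\kappa^\circ_{jk}(\mathbf 1_{x_j}-\mathbf 1_{y_k})^{\otimes2t}\quad\text{and}\quad\hat{\mathbb E}_j\,\omega(x_j)(\mathbf 1_{x_j}-\theta)^{\otimes2t}.
$$
Each entry has expected absolute deviation at most $M^{-1/2}$. For the first tensor, this follows by splitting the pairs into $M$ cyclic diagonals, each consisting of $M$ independent terms. By Markov's inequality, each tensor is within 1 of its mean in entrywise $\ell_1$ norm with probability at least $0.99$.

By the first part of Lemma B.2, the last two quantities in (B.1) then exceed their population versions by at most $1\le B$. The population versions are at most $B$. This follows from $\omega P\le\theta$, nonnegativity of the integrands, and Lemma B.2, with Jensen's inequality used for $f_v$. We assume (B.1) from now on.

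*Step 2: the program keeps many pairs associated with $\theta$.* Since $J(\kappa)\ge J(0)-\alpha^2/16$, we have $c(\kappa)\le64B/\alpha^2$. The weights $\kappa'=\kappa+(1-\kappa)\kappa^\circ$, defined entrywise, are feasible and satisfy $c(\kappa')\le c(\kappa)+2B$. The inequality $J(\kappa')\le J(\kappa)+\alpha^2/16$ therefore gives $\hat{\mathbb E}(1-\kappa)\kappa^\circ\le\alpha^2/8$.

Define
$$
r_j=\hat{\mathbb E}_k\kappa_{jk},\qquad\ell_k=\hat{\mathbb E}_j\,\omega(x_j)\kappa_{jk},\qquad W=\hat{\mathbb E}_j\,\omega(x_j)r_j=\hat{\mathbb E}_k\ell_k.
$$
Then $W\ge\hat{\mathbb E}\kappa\kappa^\circ\ge\alpha^2/8$. Since $f_v(y_k)=f_v(x_j)-\langle v,\mathbf 1_{x_j}-\mathbf 1_{y_k}\rangle$, we also have
$$
A:=\sup_{v\in\mathcal V}\hat{\mathbb E}_k\,\ell_kf_v(y_k)^{2t}\le2^{2t-1}\{c(\kappa)+2B\}\le33\cdot4^tB/\alpha^2 .
$$

*Step 3: many row means are accurate.* Let $p=2t/(2t-1)$, and consider rows with $\omega(x_j)>0$. Columns with $\ell_k=0$ contribute nothing to these rows and are omitted. By Hölder's inequality and $\kappa_{jk}^p\le\kappa_{jk}$,
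$$
r_j\|\mu_j-\theta\|_{\mathcal V}=\sup_{v\in\mathcal V}\hat{\mathbb E}_k\,\kappa_{jk}f_v(y_k)\le A^{1/(2t)}\big(\hat{\mathbb E}_k\,\kappa_{jk}\ell_k^{1-p}\big)^{1/p}.
$$
Multiply by $\omega(x_j)\le\omega(x_j)^{1/p}$, average over $j$, and apply Jensen's inequality twice:
$$
\hat{\mathbb E}_j\,\omega(x_j)r_j\|\mu_j-\theta\|_{\mathcal V}\le A^{1/(2t)}\big(\hat{\mathbb E}_k\ell_k^{2-p}\big)^{1/p}\le A^{1/(2t)}W^{1-1/t}.
$$
Under the probability weights $\omega(x_j)r_j/(MW)$, the mean of $\|\mu_j-\theta\|_{\mathcal V}$ is thus at most
$$
A^{1/(2t)}W^{-1/t}\le2\sqrt{20tR}\,(2112/\alpha^6)^{1/(2t)}\le2e\sqrt{20tR}\le25\sqrt{tR}.
$$

Rows carrying at least half of this weight satisfy $\|\mu_j-\theta\|_{\mathcal V}\le50\sqrt{tR}\le R/4$. Since $\omega(x_j)r_j\le1$, they make up a fraction at least $W/2\ge\alpha^2/16$ of all rows. By Lemma B.1, Refine succeeds with probability at least $0.97\alpha^2/16\ge\alpha^2/20$.

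Finally, any two products are at distance $\Delta\le2n$. A run makes at most $\log_2(2n)$ calls, each with fresh samples. This proves the second assertion. $\square$

### C. Proofs of Propositions 3.1 and 3.2

**Proof of Proposition 3.1.** Let $g=(p-\hat p)/(p+\hat p)$. Since $(p+\hat p)/2\in\mathcal C$ and
$$
\log\frac{p+\hat p}{2\hat p}=-\log(1-g)\ge g,
$$
the sample mean of $g$ is at most $\varepsilon^2$.

Each set $\{g>z\}=\{(1-z)p-(1+z)\hat p>0\}$ is the positivity set of a function in a fixed linear space of dimension at most $s$. These sets form a class of VC dimension at most $s$. With $m'$ samples, their empirical probabilities are uniformly accurate to $O(\sqrt{\{s+\log(2/\delta)\}/m'})$, with probability at least $1-\delta/2$ (Devroye and Lugosi 2001). Integrating over $z\in[-1,1]$ gives $\mathbb E_Pg\le2\varepsilon^2$.

Put $T=\sum_x(p-\hat p)^2/(p+\hat p)$ and $h_0=h(P,p)$. Then $\mathbb E_pg=T/2$ and $\mathbb E_pg^2\le T$. By the Cauchy–Schwarz inequality,
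$$
\mathbb E_pg-\mathbb E_Pg\le h_0\,\|(\sqrt p+\sqrt P)g\|_2\le h_0(2\sqrt T+h_0)\le T/4+5h_0^2 .
$$
Hence $h^2(p,\hat p)\le T\le8\varepsilon^2+20h_0^2$, and the triangle inequality gives the result. $\square$

**Proof of Proposition 3.2.** Diagonalizing the matrices $\rho_a$ writes $\hat P$ as a mixture of the uniform distribution and at most $L(nq)^d$ distributions $p=g^2$. Each $g$ is a unit vector in $V_d(Q)$ for some anchor $Q$.

By (A.2), $\langle|g|,G_Q|g|\rangle\le\langle g,G_Qg\rangle\le d$. Since $2(1-\beta)\le2(1-\beta^2)$ on $[0,1]$, this gives $\sum_i\mathbb E_ph^2(p_i(\cdot\mid X_{-i}),Q_i)\le2d$.

Let $\tilde Q_{is}=(1-1/n)Q_{is}+1/(nq)$, so that $h^2(Q_i,\tilde Q_i)\le2/n$. We use the inequality $\mathrm{KL}(\mu\|\nu)\le(2+\log\|\mu/\nu\|_\infty)h^2(\mu,\nu)$ (Birgé and Massart 1998). Together with (1.1), it yields
$$
\mathrm{DTC}(p)\le\mathcal E(p,\tilde Q)\le(4d+4)\{2+\log(nq)\}.
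$$
By (1.1) again, mixing adds at most $\log\{L(nq)^d+1\}$. Thus $\mathrm{DTC}(\hat P)\le\hat D$ for a known $\hat D=O\{d\log(nq)\}$.

Theorem 1.9 of Chen, Cong and Li (2025) gives an unmasking schedule with at most $2+(1+\log n)(1+\lceil\hat D/\varepsilon^2\rceil)$ steps and the following property. When it is run with the exact conditional marginals of any distribution with DTC at most $\hat D$, the expected KL divergence from that distribution to the output law is at most $\varepsilon^2$. Apply this to $\hat P$, and use convexity and $h^2\le\mathrm{KL}$. $\square$

### D. Proof of Theorem 3.1

Choose $P^*\in\mathcal P_D$ with $h(P,P^*)=\eta$, and apply Lemma 3.1.

*Most anchors are heavy.* Let $K_y=\mathrm{KL}(P^y\|P^*)+\mathrm{KL}(P^y\|Q^y)$. By Lemma 3.1 and (1.1), $\mathbb EK_Y\le9D$. The set $Z=\{x:P(x)<P^*(x)/4\}$ has $P^*(Z)\le4\eta^2$. Call $y$ *good* if $K_y\le K$ and $P^y(Z)\le1/2$. By Markov's inequality, $Y$ fails to be good with probability at most $9\varepsilon^2+8\eta^2$.

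For any distributions $\mu,\nu$, the bound $\log z\le z/e$ gives $\mathbb E_\mu\{\log(\mu/\nu)\}_+\le\mathrm{KL}(\mu\|\nu)+1/e$. For good $y$, Markov's inequality therefore shows that
$$
P^y(x)\le e^{4(K+1)}\min\{P^*(x),Q^y(x)\}
$$
on a set of $P^y$-probability at least $3/4$. Removing $Z$ leaves probability at least $1/4$, and on the remaining set $\min(P,Q^y)\ge e^{-4(K+1)}P^y/4$. Thus $Q^y$ is $\alpha$-heavy.

*Most anchors are found.* Call a good $y$ *covered* if $\Delta(Q^{(a)},Q^y)\le R_0$ for some $a$. By Theorem 3.2 and the choice of $L$, each good $y$ is uncovered with probability at most $\delta\varepsilon^2/2$. With probability at least $1-\delta/2$, the good but uncovered values therefore have total mass at most $\varepsilon^2$ under the law of $Y$. Condition on such a list.

*The model contains a good approximation.* For each covered $y$, apply Lemma 3.2 with $d_0=\lceil K\rceil$. By the choice of $d$, there is a unit vector $g_y$ in one of the spaces $V_d(Q^{(a)})$ with
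$$
h^2(P^y,g_y^2)\le4\,\mathcal E(P^y,Q^y)/K+4\varepsilon^2 .
$$
For all other $y$, take $g_y=\sqrt{Q^{(1)}}$. Joint convexity gives
$$
h^2(P^*,\mathbb Eg_Y^2)\le16D/K+4\varepsilon^2+2(10\varepsilon^2+8\eta^2)\le40\varepsilon^2+16\eta^2 .
$$
The distribution $p=(1-\varepsilon^2)\mathbb Eg_Y^2+\varepsilon^2q^{-n}$ belongs to $\mathcal C$ and is within $\sqrt2\,\varepsilon$ of $\mathbb Eg_Y^2$. Hence $h(P,p)\le5\eta+8\varepsilon$. The span of $\mathcal C$ has dimension at most $L(nq)^{2d}+1$. Proposition 3.1 now gives $h(P,\hat P)\le30\eta+51\varepsilon$, with total failure probability at most $\delta$.

*Cost.* We have $L\le(nq)^{O(d)}\log(2/\delta)$, and both $M$ and $1/\varepsilon$ are at most $(nq)^{O(d)}$. Pseudo-expectations are described by one positive semidefinite constraint for each product of at most $t$ constraints of $\mathcal V$. So $c(\kappa)$ is the value of a semidefinite program of size $(nq)^{O(t)}$. Its feasible set is bounded, and it contains the moments of every probability measure on $[-n^{-1/2},n^{-1/2}]^{nq}$.

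Program (2.2) maximizes a concave function over a cube. The likelihood fit maximizes a concave function over positive semidefinite blocks of total trace one, with all probabilities at least $\varepsilon^2q^{-n}$. The ellipsoid method solves these programs to the required additive accuracy in time polynomial in their size (Grötschel, Lovász and Schrijver 1988). $\square$

### E. Proofs of Theorem 3.3 and Corollary 3.1

**Proof of Theorem 3.3.** Let $r=\lfloor q/2\rfloor$, and identify $2r$ of the symbols with pairs $(\sigma,\lambda)\in\{\pm1\}\times[r]$. Let $U$ be uniform on strings of these symbols. Index $a\in\mathbb R^N$ by a set $I\subseteq[n]$ of size $b$ and a labeling in $[r]^I$. With $\tau=16\varepsilon\le1/2$, define
$$
g_a(x)=\binom nb^{-1/2}\sum_{|I|=b}a_{I,\lambda_I}\prod_{i\in I}\sigma_i,\qquad P_a=(1+\tau\tanh g_a)\,U .
$$
Since $b$ is odd, $g_a$ changes sign when all the $\sigma_i$ do. Hence $P_a$ is a probability distribution. By orthogonality,
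$$
\mathbb E_Ug_a^2=\|a\|^2/N,\qquad\sum_i\mathbb E_U\operatorname{Var}_i(g_a)=b\|a\|^2/N,
$$
where $\operatorname{Var}_i$ is the variance over coordinate $i$.

Bounding KL by the chi-squared divergence gives $\mathrm{TC}(P_a)\le\mathrm{KL}(P_a\|U)\le\tau^2$. Apply the same bound to each conditional law. As $P_a/U\ge1/2$ and $\tanh$ is 1-Lipschitz,
$$
\mathrm{DTC}(P_a)\le\mathcal E(P_a,U)\le2\tau^2\sum_i\mathbb E_U\operatorname{Var}_i(\tanh g_a)\le2\tau^2b\|a\|^2/N .
$$
Thus $P_a$ lies in the stated class whenever $\|a\|^2\le2N$. Let the prior $\Pi$ be the standard Gaussian law on $\mathbb R^N$ conditioned on this event, whose probability is at least $1/2$.

Fix a distribution $P'$, and put $\Phi(a)=\mathbb E_U|\tanh g_a-(P'/U-1)/\tau|$. Then $\mathrm d_{\rm TV}(P_a,P')\ge8\varepsilon\,\Phi(a)$, and $\Phi$ is $N^{-1/2}$-Lipschitz. For standard Gaussian $a$, each $g_a(x)$ has the law of a standard normal variable $\xi$. Since $\tanh\xi$ has median zero,
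$$
\mathbb E\Phi\ge\mathbb E|\tanh\xi|\ge\tanh(1/2)\,\mathbb P(|\xi|\ge1/2)>1/4 .
$$
Gaussian concentration gives $\mathbb P(\Phi\le1/8)\le e^{-N/128}$, and therefore
$$
\Pi\{a:\mathrm d_{\rm TV}(P_a,P')\le\varepsilon\}\le2e^{-N/128}.\tag{E.1}
$$

Let $a\sim\Pi$. By Fano's inequality and (E.1), an estimator that succeeds with probability at least $1/2$ requires mutual information at least
$$
\tfrac12(N/128-\log2)-\log2\ge N/256-2
$$
between $a$ and the samples. This information is at most $m\sup_a\mathrm{KL}(P_a\|U)\le256m\varepsilon^2$. $\square$

**Proof of Corollary 3.1.** Put $k=\log m/\log(nq)$. For $D\ge1$ and $\delta=\varepsilon$, the cost in Theorem 3.1 is at most $(nq)^{CD/\varepsilon^2}$. Taking $\varepsilon=\sqrt{CD/k}$ gives risk at most $52\varepsilon$. If this $\varepsilon$ exceeds $1/2$, the upper bound is trivial.

For the lower bound, choose an odd $b\in[8k,10k]$ and let $\varepsilon^2=D/(1024b)$. The hypotheses give $n\ge100$, $m\ge200$, $b\le\sqrt n$ and $\varepsilon\le1/32$. By (3.1), $N\ge m^2$, so the sample size required by Theorem 3.3 is at least $(m^2-512)/64>m$. Every estimator therefore has worst-case risk at least $\varepsilon/2\gtrsim\sqrt{D/k}$. $\square$
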